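\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\head}[1]{\vskip 3mm\noindent{\bf #1}}

\begin{document}
\title[Breakdown of Muskat Interfaces Touching the Bottom]
{The 2D Muskat Problem on the Half-plane: \\ Finite Time Breakdown of All Non-trivial Interfaces Touching the Bottom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zlato\v s proved that a Muskat interface which touches the impermeable bottom of the half-plane becomes singular in finite time if its slope is at most $\frac3{10}$ and it is periodic or asymptotic to a positive constant. We show that every non-zero interface in his well-posedness class that touches the bottom breaks down in finite time, whatever its slope, order of contact, or behavior at infinity. This includes all compactly supported data, and the lifespan obeys a universal scale-invariant bound. The singularity occurs in the stable regime whenever the initial slope is at most $\sqrt3$, which is the exact threshold for the slope maximum principle. The main tool is a monotonicity formula centered at a moving contact point.
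\end{abstract}

\maketitle

\section{Introduction and Main Results}\label{S1}

In the {\it Muskat problem}, two immiscible fluids with densities $\rho_1>\rho_0$ are driven through a porous medium by gravity. When their viscosities agree, the density $\rho\in\{\rho_0,\rho_1\}$, velocity $u$, and pressure $p$ satisfy, in suitable units,
\[
\partial_t\rho+u\cdot\nabla\rho=0,\qquad u=-\nabla p-(0,\rho),\qquad \nabla\cdot u=0 .
\]
One speaks of the {\it stable regime} when the interface is a graph with the lighter fluid on top. On $\R^2$ this regime is locally well-posed \cite{CG1}. Interfaces with slopes below 1 obey a maximum principle for the slope \cite{CG2} and stay regular \cite{Cam}, while steep ones can overturn \cite{CCFGL} and afterwards lose smoothness \cite{CCFG}.

On the half-plane $\R\times\R^+$, with an impermeable bottom, Zlato\v s developed a local theory that lets the interface touch the bottom \cite{Z1}. In \cite{Z2} he used it to find stable regime singularities. They arise from all non-zero data that touch the bottom, have slope at most $\frac3{10}$, and are either periodic or $H^3$ perturbations of a positive constant. His argument is global: the potential energy must decay at a definite rate as long as the interface stays attached to the bottom, encloses a fixed mass, and has bounded slope. It therefore does not cover steep interfaces. Nor does it cover a compactly supported mound of the heavier fluid, which can lower its energy by spreading.

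We show here that {\it contact with the bottom alone forces finite time breakdown}. Our argument takes place at a single contact point. It is motivated by the formal thin film limit $f_t=2\pi(ff_x)_x$ of the problem, for which a point at the edge of the support can wait only for a finite time. Upper bounds on waiting times for degenerate parabolic equations were obtained from weighted integrals by Chipot and Sideris \cite{CS}, and from entropies with singular weights by Fischer \cite{Fis} (see also \cite{DF}). We borrow the use of such weights from these works. Singular weights also yield blow-up for non-local transport equations \cite{CCF}. Related results include blow-up for a one-dimensional model of porous medium flow along a boundary \cite{KS}, and waiting times for a thin film Muskat system \cite{LM} and for Muskat interfaces with corners \cite{Vas}.

Two obstacles separate the Muskat problem from its thin film limit. The layer need not be thin, and we have no bound on its slope. Moreover, the contact point moves, and nearby fluid pushes it away. We overcome both by weighing only the fluid that lies under a ray of small slope emanating from the contact point. It turns out that each column of fluid outside this wedge, however tall, can only increase the weighted mass inside it. The fluid within the wedge is thin, and the errors due to its roughness are absorbed by dissipation after we average over the slope of the ray.

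To rule out overturning, we also extend the slope maximum principle of \cite{Z2} from $\frac3{10}$ to its optimal range (for an earlier version on strips, away from the boundary, see \cite{CGO}). We start from the same formula for $f_{xt}$ as \cite{Z2}, but an algebraic identity replaces the variational problem solved there.

\head{Basic setup and local well-posedness.}
Let $\rho_1-\rho_0=2\pi$ and let the heavier fluid occupy $\{0<x_2<f(x_1,t)\}$. Then $f\ge0$ solves (see \cite{Z1})
\begin{equation}\label{eq}
f_t(x,t)=PV\int_\R\sum_\pm\frac{y\,(f_x(x,t)\pm f_x(x-y,t))}{y^2+(f(x,t)\pm f(x-y,t))^2}\,dy .
\end{equation}
This equation is invariant under $f\mapsto f(-x,t)$ and $f\mapsto\lambda f(x/\lambda,t/\lambda)$. As in \cite{Z1,Z2}, we denote by $\|\cdot\|_{\dot C^\gamma}$ the H\"older seminorm on $\R$ and let
\[
\|g\|_{\ddot C^\gamma}:=\sup_{|x-y|\ge1}\frac{|g(x)-g(y)|}{|x-y|^\gamma},\qquad
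\|g\|_{\tilde H^3_\gamma}:=\sum_{j=1}^3\sup_{x\in\R}\|g^{(j)}\|_{L^2([x-1,x+1])}+\|g\|_{\ddot C^{1-\gamma}} .
\]

\begin{theorem}[Zlato\v s \cite{Z1}]\label{T1}
Let $\gamma\in(0,1]$, $\psi\ge0$, and $\|\psi\|_{\tilde H^3_\gamma}<\infty$. There are $T_\psi\in(0,\infty]$ and a unique classical solution $f\ge0$ to \eqref{eq} on $\R\times[0,T_\psi)$ with $f(\cdot,0)=\psi$ and
\[
\sup_{t\in[0,T]}\big(\|f(\cdot,t)\|_{\tilde H^3_\gamma}+\|f_t(\cdot,t)\|_{W^{1,\infty}}\big)<\infty\qquad\text{for all }T<T_\psi .
\]
The time $T_\psi$ has a positive lower bound depending only on $\gamma$ and on an upper bound for $\|\psi\|_{\tilde H^3_\gamma}$. If $T_\psi<\infty$, then $\int_0^{T_\psi}\|f_x(\cdot,t)\|_{C^{1,\gamma'}}^4dt=\infty$ for each $\gamma'\in(0,1]$.
\end{theorem}

Our breakdown argument needs less regularity than this. We call $f$ a {\it $C^{1,1}$ solution on $[0,T]$} if $0\le f\in C^1(\R\times[0,T])$ solves \eqref{eq} and, for some $\gamma\in(0,1]$,
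\[
\sup_{t\in[0,T]}\big(\|f_t(\cdot,t)\|_{L^\infty}+\|f_x(\cdot,t)\|_{W^{1,\infty}}+\|f(\cdot,t)\|_{\ddot C^{1-\gamma}}\big)<\infty .
\]
The solutions from Theorem \ref{T1} are of this type for each $T<T_\psi$.

\head{Main results.}
The following is our main theorem.

\begin{theorem}\label{T2}
Let $\gamma,\psi,f$ be as in Theorem \ref{T1}, with $\psi\not\equiv0$ and $\psi(x_0)=0$ for some $x_0\in\R$.

(i) With a universal constant $C$ we have
\begin{equation}\label{life}
T_\psi\le T^*:=C\inf_{\sigma\in(0,1]}\sigma\left(\int_\R\frac{\min\{\psi(x),\sigma|x-x_0|\}}{|x-x_0|^{5/2}}\,dx\right)^{-2}<\infty .
\end{equation}
In fact, if $T>T^*$, then no $C^{1,1}$ solution on $[0,T]$ has initial value $\psi$.

(ii) If also $\|\psi'\|_{L^\infty}\le\sqrt3$, then for each $\gamma'\in(0,1]$ we have
\[
\|f_x\|_{L^\infty(\R\times[0,T_\psi))}\le\|\psi'\|_{L^\infty}\qquad\text{and}\qquad\int_0^{T_\psi}\|f_{xx}(\cdot,t)\|_{\dot C^{\gamma'}}^4\,dt=\infty .
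\]
\end{theorem}

{\it Remarks.} 1. In particular, no non-zero $0\le\psi\in C_c^\infty(\R)$ yields a global solution. So a singularity does not require two fronts that approach each other.
\smallskip

2. Taking $\sigma\to0$ in \eqref{life} gives $T_\psi\le C/\psi''(x_0)$, and taking $\sigma=\eps$ gives $T_{\eps\psi}\le C_\psi\eps^{-1}$ for $\eps\in(0,1]$, for any order of contact. The latter is the time scale of the thin film limit. We do not prove a matching lower bound, but Theorem \ref{T1} applied to $\eps^{3/2}\psi(\eps^{-1/2}x)$ and scaling show that $T_{\eps\psi}\ge c_\psi\eps^{-1/2}$.
\smallskip

3. Contact at infinity also suffices. We show in Section \ref{S2} that $T_\psi<\infty$ if some translates of $\psi$ converge locally uniformly to a function that has a zero but does not vanish identically. This covers all almost periodic $\psi\not\equiv0$ with $\inf\psi=0$.
\smallskip

4. For slopes above $\sqrt3$ we do not exclude that the breakdown is due to overturning. We also do not claim that the first singularity appears at the contact point originating from $x_0$.
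\smallskip

Part (i) rests on the following monotonicity formula.

\begin{theorem}\label{T3}
There is a universal $\sigma_0\in(0,1)$ with the following property. If $f$ is a $C^{1,1}$ solution on $[0,T]$ and $f(x_0,0)=0$, then there is $X\in C^1([0,T])$ with $X(0)=x_0$ and $f(X(t),t)\equiv0$ such that with
\begin{gather*}
\mu_\sigma(x,t):=\min\left\{\frac{f(X(t)+x,t)}x,\,\sigma\right\},\\
M_\sigma(t):=\int_0^\infty\frac{\mu_\sigma(x,t)}{x^{3/2}}\,dx,\qquad N_\sigma(t):=\int_0^\infty\frac{\mu_\sigma(x,t)^2}{x^{5/2}}\,dx,
\end{gather*}
the function $I_\eps:=\int_0^\eps M_\sigma\,\sigma^{-5/4}d\sigma$ is Lipschitz on $[0,T]$ for each $\eps\in(0,\sigma_0]$, and
\begin{equation}\label{mono}
I_\eps'(t)\ge\int_0^\eps N_\sigma(t)\,\sigma^{-5/4}d\sigma\qquad\text{for a.e. }t\in[0,T].
\end{equation}
\end{theorem}

Part (ii) also uses the sharp maximum principle for the slope.

\begin{theorem}\label{T4}
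(i) If $f$ is from Theorem \ref{T1} and $\|\psi'\|_{L^\infty}\le\sqrt3$, then $\|f_x(\cdot,t)\|_{L^\infty}$ is non-increasing on $[0,T_\psi)$.

(ii) For each $a>\sqrt3$ there is $0\le\psi\in C_c^\infty(\R)$ with $\|\psi'\|_{L^\infty}=a$ such that $\|f_x(\cdot,t)\|_{L^\infty}>a$ for all small $t>0$.
\end{theorem}

Section \ref{S2} derives Theorem \ref{T2} from these two results, and Section \ref{S3} contains the short proof of Theorem \ref{T4}. In Section \ref{S4} we reduce Theorem \ref{T3} to two lemmas, which are proved in Sections \ref{S5} and \ref{S6}. Throughout, $C$ denotes universal constants and $C_f$ constants that may depend on $f$ and $T$. Both can change from line to line.

\section{Proof of Theorem \ref{T2}}\label{S2}

Let $f$ be a $C^{1,1}$ solution on $[0,T]$ with initial value $\psi$, and let $\eps\in(0,\sigma_0]$. For any $R>0$, the Cauchy--Schwarz inequality on $(0,R)$ and $\mu_\sigma\le\sigma$ on $(R,\infty)$ give
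\[
M_\sigma\le(2N_\sigma)^{1/2}R^{1/4}+2\sigma R^{-1/2}.
\]
Choosing $R^{1/2}=4\sigma/M_\sigma$ when $M_\sigma>0$, we find $N_\sigma\ge M_\sigma^3/(32\sigma)$. H\"older's inequality yields
\[
I_\eps^3\le\left(\int_0^\eps\sigma^{-3/4}d\sigma\right)^2\int_0^\eps M_\sigma^3\,\sigma^{-9/4}d\sigma=16\sqrt\eps\int_0^\eps M_\sigma^3\,\sigma^{-9/4}d\sigma ,
\]
so \eqref{mono} implies $I_\eps'\ge I_\eps^3/(512\sqrt\eps)$. Since $M_\sigma/\sigma$ is non-increasing in $\sigma$, we also have $I_\eps\ge\frac43\eps^{-1/4}M_\eps$. As $I_\eps$ is finite on $[0,T]$, it follows that
\[
T\le256\sqrt\eps\,I_\eps(0)^{-2}\le144\,\eps\,M_\eps(0)^{-2}.
\]
Here $M_\eps(0)$ is the part over $x>x_0$ of the integral in \eqref{life} with $\sigma=\eps$. By reflection, the same bound holds with the part over $x<x_0$. The values $\sigma\in(\sigma_0,1]$ only affect the constant, because for them $\min\{\psi,\sigma_0|x-x_0|\}\ge\sigma_0\min\{\psi,\sigma|x-x_0|\}$. This proves (i).

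Part (ii) follows from (i), Theorem \ref{T4}(i), the last claim in Theorem \ref{T1}, and the interpolation bound $\|f_x\|_{C^{1,\gamma'}}\le C(\|f_x\|_{L^\infty}+\|f_{xx}\|_{\dot C^{\gamma'}})$.

To justify Remark 3, let $\psi(x_n+\cdot)\to\tilde\psi$ locally uniformly and $T<T_\psi$. Along a subsequence, $f(x_n+\cdot,\cdot)$ and $f_x(x_n+\cdot,\cdot)$ converge locally uniformly on $\R\times[0,T]$. By \eqref{dom} below and dominated convergence, the limit is a $C^{1,1}$ solution with initial value $\tilde\psi$. The above argument then bounds $T$ in terms of $\tilde\psi$ alone.

\section{Proof of Theorem \ref{T4}}\label{S3}

We drop $t$ from the notation and let $r_\pm(y):=f(x)\pm f(x-y)$. At points where $f'(x)\ne0$, and so $f(x)>0$, differentiation of \eqref{eq} gives (see \cite[Section 4]{Z2})
\begin{equation}\label{fxt}
\partial_tf'(x)=f''(x)\sum_\pm PV\!\int_\R\frac{y\,dy}{y^2+r_\pm^2}-2\sum_\pm PV\!\int_\R h_{f'(x)}(y,r_\pm)\,dy ,
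\end{equation}
where
\[
h_a(y,r):=\frac{(ay-r)(y+ar)}{(y^2+r^2)^2}=\frac12\Im\frac{(1+ia)^2}{(y+ir)^2}.
\]
For $t\le T<T_\psi$, the first two integrals are bounded by $C_f$ \cite[Section 2]{Z1}. We have $|h_a(y,r)|\le(1+a^2)/(y^2+r^2)$ and $r_+\ge f(x)\ge f'(x)^2/C_f$. Since $f''$ is bounded in $C^{1/2}$, also
\[
\left|h_{f'(x)}(y,r_-)-\frac{f''(x)}{2(1+f'(x)^2)\,y}\right|\le C_f|y|^{-1/2}\qquad(|y|\le1).
\]
So the even parts of the last two integrands in \eqref{fxt} have an integrable majorant that is uniform where $|f'(x)|$ is bounded away from 0. In particular, $f_{xt}$ is continuous where $f_x\neq0$.

\head{An identity.}
Let $a>0$, $\omega:=1+ia$, and
\begin{equation}\label{Om}
\Omega_a(y,r):=\frac1{y^2}-\Re\frac{\omega^3}{(y+ir)^2}=\frac{(r-ay)^2\,\big[(r+ay)^2+(3-a^2)y^2\big]}{y^2\,(y^2+r^2)^2}.
\end{equation}
For any Lipschitz function $r$, writing $1+ir'=\bar\omega+i(a+r')$ gives
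\[
-\frac d{dy}\Im\frac{\omega^3}{y+ir}=2(1+a^2)h_a(y,r)+(a+r')\big(y^{-2}-\Omega_a(y,r)\big).
\]
Assume that $f'(x)=a$ and $f''(x)=0$. We add these identities for $r_\pm$, use $r_+'+r_-'=0$, and integrate over $|y|>\xi$. Since $r_+(0)>0$ and $r_-(y)=ay+o(y^2)$, the left side integrates to $2\xi^{-1}\Im\omega^2+o(1)=4a\xi^{-1}+o(1)$ as $\xi\to0$. This cancels the integral of $2ay^{-2}$, and therefore
\begin{equation}\label{id}
2(1+a^2)\sum_\pm PV\!\int_\R h_a(y,r_\pm)\,dy=\sum_\pm\int_\R(a+r_\pm')\,\Omega_a(y,r_\pm)\,dy .
\end{equation}
This stays true in the limiting case $r_+\equiv\infty$, if we let $h_a(y,\infty):=0$, $\Omega_a(y,\infty):=y^{-2}$, and $r_+':=-r_-'$.

If $a=\|f'\|_{L^\infty}\le\sqrt3$, then the integrands on the right side of \eqref{id} are non-negative. The weights $a+r'_\pm$ add up to $2a$, and both $\Omega_a(y,r_\pm)$ are positive for large $|y|$ because $f$ grows sublinearly. Hence \eqref{id} is strictly positive in this case.

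\head{Proof of (i).}
The function $m(t):=\|f_x(\cdot,t)\|_{L^\infty}$ is continuous, and $f$ is constant from any time at which $m$ vanishes. So if (i) fails, there is $t_*$ with $a:=m(t_*)\in(0,\sqrt3]$ and $m>a$ immediately after $t_*$. By the mean value theorem, and after possibly reflecting $f$, there are $x_n\in\R$ and $t_n\to t_*$ with $f_x(x_n,t_n)>a$ and $f_{xt}(x_n,t_n)>0$.

Along a subsequence, $f(x_n,t_n)\to d\in(0,\infty]$ and $f(x_n+\cdot,t_n)-f(x_n,t_n)\to F$ in $C^2_{\rm loc}$. The limit $F$ grows sublinearly and has $F'(0)=a=\|F'\|_{L^\infty}$, so $F''(0)=0$. By \eqref{fxt} and dominated convergence,
\[
f_{xt}(x_n,t_n)\to-2\sum_\pm PV\!\int_\R h_a(y,r_\pm)\,dy ,
\]
where now $r_-(y)=-F(-y)$ and $r_+(y)=2d+F(-y)$. This is negative by \eqref{id}, a contradiction.

\head{Proof of (ii).}
It suffices to find $\psi$ with $\psi'(0)=a=\|\psi'\|_{L^\infty}$ and $\psi(0)=1$ for which the right side of \eqref{id} at $x=0$ is negative. With $G(y):=\psi(-y)$ we have $r_\pm=1\pm G$. For $G(y)=|1-ay|$, which is the extremal profile found in \cite{Z2}, both integrands vanish identically.

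Now change $G'$ from $a$ to $-a$ on $(L,L+\kappa L)$, with $L$ large and $\kappa>0$ small. On this interval only the term $2a\,\Omega_a(y,r_-)$ is present, and $r_-/y=-a+O(\kappa+L^{-1})$. By \eqref{Om} and $a^2>3$, its integral is at most $-c_a\kappa/L$ for some $c_a>0$. For $y>L+\kappa L$ only the term $2a\,\Omega_a(y,ay-2a\kappa L)$ is present, and its integral is $O(\kappa^2/L)$. So the total is negative for suitable $\kappa$ and $L$.

Replacing $G$ by $\min\{G,a(L'-|y|)_+\}$ with large $L'$ changes the total by $O(1/L')$. Finally, mollify with an even kernel of small support. The integrands still vanish near $y=0$, so the total stays negative by dominated convergence.

\section{Proof of Theorem \ref{T3}}\label{S4}

We again mostly drop $t$. For $a,b\ge0$, $s\in\R\setminus\{0\}$, and $\zeta\in\mathbb C\setminus i\R$ let
\[
K(a,b,s):=2\arctan\frac as-\arctan\frac{a+b}s-\arctan\frac{a-b}s,\qquad v_b(\zeta):=\frac{2b^2}{\zeta(\zeta^2+b^2)} .
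\]
These are odd in $s$ and $\zeta$, respectively. The function $K$ vanishes when $ab=0$, and
\begin{equation}\label{K}
\partial_aK+i\partial_sK=v_b(s+ia),\qquad k(a,b,s):=\partial_bK=\frac s{s^2+(a-b)^2}-\frac s{s^2+(a+b)^2}.
\end{equation}
It follows that $sk\ge0$ and
\begin{equation}\label{Kb}
|v_b^{(j)}(\zeta)|\le\frac{Cb^2}{|\Re\zeta|^{3+j}}\quad(j=0,1,2),\qquad|K(a,b,s)|\le\min\left\{\pi,\frac{2ab^2}{|s|^3}\right\}.
\end{equation}

\head{The flux and the contact point.}
Since $f\ge0$ and $f''$ is bounded, we have
\begin{equation}\label{pos}
|f'(x)|\le C_f\sqrt{f(x)}\qquad\text{and}\qquad f(x-y)\le C_f(f(x)+y^2).
\end{equation}
With $a:=f(x)$, $b:=f(x-y)$, and $d_\pm:=y^2+(a\pm b)^2$, the integrand in \eqref{eq} is
\begin{equation}\label{forms}
\Theta=\frac{2yf'(x)}{d_+}+\frac{4aby\,(f'(x)-f'(x-y))}{d_+d_-}=f'(x)\left(\frac y{d_+}+\frac y{d_-}\right)-\frac{4aby\,f'(x-y)}{d_+d_-}.
\end{equation}
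Hence
\begin{equation}\label{dom}
|\Theta|\le\frac{C_f}{|y|^{1/2}}\quad(|y|\le1),\qquad\left|\Theta-\frac{2f'(x)}y\right|\le\frac{C_f(1+a)^2}{|y|^{1+2\gamma}}\quad(|y|\ge1).
\end{equation}
We have $\Theta=\partial_x\sum_\pm\arctan\frac{f(x)\pm f(x-y)}y$, and $\arctan\frac ay$ is odd in $y$. So integrating \eqref{eq} in $x$, which \eqref{dom} permits, shows that
\begin{equation}\label{flux}
f_t=-\partial_x\int_\R K(f(x),f(y),x-y)\,dy .
\end{equation}

Next let
\[
U(x,t):=\int_{|y|>\sqrt{f(x,t)}}v_{f(x-y,t)}(y)\,dy .
\]
The integrand is bounded by $C_f|y|$, and by $C_f(1+a)^2|y|^{-1-2\gamma}$ for $|y|\ge1$. So $U$ is continuous, and it is bounded on $\{f\le1\}$. We claim that
\begin{equation}\label{tr}
|f_t+Uf_x|\le C_ff\qquad\text{on }\{f\le1\}.
\end{equation}
For $|y|<\sqrt a$ we use the first form in \eqref{forms}. By \eqref{pos} we have $b\le C_fa$ and $|d_+(y)-d_+(-y)|\le C_fa^{3/2}|y|$ there, so the even part of $\Theta$ is bounded by $C_fa^2/(y^2+a^2)$. For $|y|>\sqrt a$ we use the second form. Since $\frac{2y}{y^2+b^2}=\frac2y-v_b(y)$, Taylor's formula in $a$ and \eqref{pos} give
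\[
\left|\Theta-f'(x)\left(\frac2y-v_b(y)\right)\right|\le\frac{C_fa^2}{|y|^3}+C_fa\min\{1,y^{-2}\}.
\]
Integration in $y$ proves \eqref{tr}.

By Peano's theorem there is a solution to $X'=U(X,t)$ with $X(0)=x_0$. Gronwall's inequality and \eqref{tr} show that $f(X(t),t)=0$, so $X'$ is bounded and $X$ exists on $[0,T]$. {\it From now on we shift $f$ and $U$ by $X(t)$}, so that the contact point is at the origin. Then $f(x)\le C_fx^2$, and \eqref{flux} becomes
\begin{equation}\label{flux2}
f_t=-\partial_x\big[\Psi(x,f(x))\big],\qquad\Psi:=\int_\R Z_{y,f(y)}\,dy,\qquad Z_{y,b}(x,z):=K(z,b,x-y)+z\,v_b(y).
\end{equation}

On $\{f\le1\}$ we have $|U(x)-U(0)|\le C_f\min\{|x|,1\}$. To see this for $|x|\le1$, write $U(x)$ as the integral of $v_{f(y)}(x-y)$ over $|x-y|>\sqrt{f(x)}$. The points with $|y|\le2|x|+\sqrt{f(x)}$ contribute at most $C_fx^2$ to $U(x)$ and to $U(0)$, and at the remaining points the integrands differ by at most $C|x|f(y)^2y^{-4}$. Together with \eqref{pos}, \eqref{tr}, and boundedness of $f_t$, this shows that the shifted $f$ satisfies
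\begin{equation}\label{ft}
|f_t(x)|\le C_f\min\{|x|,1\}\min\big\{\sqrt{f(x)},1\big\}\le C_f\min\{x^2,1\}.
\end{equation}

\head{The derivative of $I_\eps$.}
Let $\varphi(x):=x^{-5/2}$ and
\[
E_\sigma:=\{x>0\,|\,f(x)>\sigma x\},\qquad\dot M_\sigma:=\int_{\R^+\setminus E_\sigma}\varphi f_t\,dx .
\]
We have $M_\sigma=\int_0^\infty\varphi\min\{f,\sigma x\}\,dx\le C_f\sqrt\sigma$, so $I_\eps$ is finite, and $M_\sigma$ is a primitive of $\dot M_\sigma$ in $t$. By \eqref{ft},
\[
\int_0^\eps|\dot M_\sigma|\,\sigma^{-5/4}d\sigma\le4\int_{\R^+\cap\{f>0\}}\varphi\,|f_t|\left(\frac xf\right)^{1/4}dx\le C_f\int_0^\infty\min\{x^{-3/4},x^{-9/4}\}\,dx .
\]
So $I_\eps$ is Lipschitz and $I_\eps'=\int_0^\eps\dot M_\sigma\,\sigma^{-5/4}d\sigma$ for a.e.\ $t$.

Fix $t$. The function $f(x)/x$ is $C^1$ on $\R^+$ and tends to 0 at both ends. Let $\sigma\in(0,\frac14)$ be one of its regular values, as almost every $\sigma$ is. Then $E:=E_\sigma$ is a finite union of bounded intervals $(l_j,r_j)$ with disjoint closures contained in $\R^+$. Let
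\[
g(x):=\min\{f(x),\sigma x\}=x\mu_\sigma(x)\quad(x>0),\qquad g(x):=0\quad(x\le0),
\]
and for a function $Z(x,z)$ define
\[
\cL[Z]:=\int_{\R^+\setminus E}\varphi'(x)Z(x,g(x))\,dx+\sum_j\Big[\varphi(x)Z(x,\sigma x)\Big]_{x=l_j}^{x=r_j}.
\]
Since $\Psi(0,0)=0$, \eqref{flux2} and \eqref{ft} give $|\Psi(x,f(x))|\le C_f\min\{x^3,x\}$ for $x>0$. Integration by parts therefore yields $\dot M_\sigma=\cL[\Psi]$. We now separate the fluid inside the wedge from the rest:
\begin{equation}\label{split}
\dot M_\sigma=\cL[\Psi_0]+\int_{\R^-\cup E}\cL\big[Z_{y,f(y)}-Z_{y,g(y)}\big]\,dy,\qquad\Psi_0:=\int_0^\infty Z_{y,g(y)}\,dy .
\end{equation}
Fubini's theorem applies here because \eqref{K} and \eqref{Kb} give
\[
|Z_{y,b}(x,g(x))|\le Cg(x)\,b^2|y|^{-3}\min\{x/|y|,1\}\qquad\text{if $y<0$ or $y\ge2x$,}
\]
so that $\int_{\R^-\cup E}|Z_{y,f(y)}-Z_{y,g(y)}|(x,g(x))\,dy\le C'\min\{x^3,x\}$ with $C'$ depending on $f$ and $E$.

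The first lemma says that the fluid outside the wedge has a favorable effect.

\begin{lemma}\label{L1}
If $\sigma$ is below a universal constant, then $\cL[Z_{y,f(y)}-Z_{y,g(y)}]\ge0$ for all $y\in\R^-\cup E$.
\end{lemma}

To state the second one, we write $s:=x-y$, $a:=g(x)$, $b:=g(y)$, $c:=\sigma y$, $H:=\max\{a,b\}$, and $r:=|a-b|$. For any $\sigma>0$ define the dissipation and the roughness
\begin{gather*}
D_\sigma:=\int_{E_\sigma}\varphi(x)\int_0^{2x}\frac{c^2(c-b)}{(s^2+c^2)(s^2+(c-b)^2)}\,dy\,dx,\\
P_\sigma:=\int_0^\infty\varphi(x)\int_{|s|\le x/4}p\,dy\,dx,\qquad\text{where}\quad p:=\frac{Hr^2}{(s^2+H^2)(s^2+r^2)} .
\end{gather*}

\begin{lemma}\label{L2}
If $\eta>0$ is below a universal constant and $\sigma\le\eta^4$, then
\[
\cL[\Psi_0]\ge20N_\sigma+C^{-1}D_\sigma-C\sqrt\eta\,P_\sigma .
\]
\end{lemma}

\head{Conclusion of the proof.}
We claim that
\begin{equation}\label{P}
P_\sigma\le C_f\sqrt\sigma\qquad\text{and}\qquad P_\sigma\le CN_\sigma+C\int_0^\sigma D_\tau\,\frac{d\tau}\tau .
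\end{equation}
By \eqref{pos}, and because $\sigma\le C_fx$ on $E$, we have $g'(x)^2\le C_f\min\{x^2,\sigma x\}$ a.e. The first bound follows from this and
\[
p\le\frac{r^2}{s^2}\left(\frac a{s^2+a^2}+\frac b{s^2+b^2}\right).
\]

For the second bound, let $|s|\le\frac x4$. Reorder $(x,y)$ as $(x',y')$ so that $\mu_\sigma(x')\ge\mu_\sigma(y')$, and let $\Delta:=(\mu_\sigma(x')-\mu_\sigma(y'))\,y'$. Then $H$ is comparable to $g(x')$ and $r\le\Delta+\mu_\sigma(x')|s|$, so
\[
p\le\frac{2H\Delta^2}{(s^2+H^2)(s^2+\Delta^2)}+C\mu_\sigma(x')^2\frac{g(x')}{s^2+g(x')^2}.
\]
The last term contributes at most $CN_\sigma$ to $P_\sigma$. If $\tau$ is in the upper half of $(\mu_\sigma(y'),\mu_\sigma(x'))$, then $x'\in E_\tau$, the number $\tau y'$ is comparable to $H$, and $\tau y'-f(y')\in[\frac\Delta2,\Delta]$. So the integral against $\frac{d\tau}\tau$ of the fraction in $D_\tau$ at $(x',y')$ is at least a universal multiple of the first term. This proves \eqref{P}.

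From \eqref{P} and Tonelli's theorem we see that $\int_0^\eps P_\sigma\sigma^{-5/4}d\sigma$ is finite and at most $C\int_0^\eps(N_\sigma+D_\sigma)\sigma^{-5/4}d\sigma$. Fix a small enough universal $\eta$ and let $\sigma_0:=\eta^4$. Integrating \eqref{split} against $\sigma^{-5/4}d\sigma$ and using the two lemmas now gives \eqref{mono}.

\head{The flux through the ray.}
Both lemmas use one more formula. For $x>0$ and $s=x-y\neq 0$, let $\zeta:=s+i\sigma x$. By \eqref{K},
\begin{equation}\label{n}
n(x,y,b):=-\frac d{dx}K(\sigma x,b,x-y)=-\Im\big[(1+i\sigma)v_b(\zeta)\big].
\end{equation}
Let $y>0$, $c=\sigma y$, and $b\ge0$. We have $\zeta-ic=(1+i\sigma)s$ and
\begin{equation}\label{w}
v_b(\zeta)-v_c(\zeta)=\frac{2\zeta(b^2-c^2)}{(\zeta^2+c^2)(\zeta^2+b^2)} .
\end{equation}
It follows that
\begin{align*}
n(x,y,b)-n(x,y,c)&=-\frac{2(b^2-c^2)}s\Im\frac\zeta{(\zeta+ic)(\zeta^2+b^2)}\\
&=2(b^2-c^2)\,\frac{(2\sigma x+c)|\zeta|^2+cb^2}{|\zeta+ic|^2\,|\zeta+ib|^2\,|\zeta-ib|^2}.
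\end{align*}
Since $|\zeta+ib|^2\le2(|\zeta|^2+b^2)$ and $\sigma x=c+\sigma s$, we conclude that
\begin{equation}\label{key}
\frac{n(x,y,b)-n(x,y,c)}{b^2-c^2}\ge\frac c{C(s^2+c^2)(s^2+(b-c)^2)}\qquad(b\ne c).
\end{equation}
We also note that as $x$ increases through $y$, the function $K(\sigma x,b,x-y)$ jumps up by $2\pi$ if $b>c$, and by $\pi$ if $b=c$.

\section{Proof of Lemma \ref{L1}}\label{S5}

We will only use the structure of $E$ and $0\le g(x)\le\sigma x$, so by scaling we can assume that $y=\pm1$. Let $b:=f(y)$ and $c:=g(y)$. Thus $c=0$ if $y=-1$ and $c=\sigma$ if $y=1$, and we can assume that $b>c$. Write
\begin{gather*}
Z:=Z_{y,b}-Z_{y,c},\qquad Y(x):=Z(x,\sigma x),\qquad A(x):=\varphi'(x)Z(x,g(x)),\qquad B:=(\varphi Y)',\\
v:=v_b,\qquad w:=v_b-v_c,\qquad\lambda:=1-c^2b^{-2},\qquad S:=v(1),\qquad q(x):=v(x-y)-v(-y).
\end{gather*}
When $y=1$, the function $Y$ jumps by $\pi$ at $x=1\in E$. Hence
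\begin{equation}\label{LZ}
\cL[Z]=\int_{\R^+\setminus E}A\,dx+\int_EB\,dx+\pi\chi_{\{y=1\}} .
\end{equation}
We will use that on $\R^+$ the function $sv(s)$ is decreasing, and that
\begin{equation}\label{lap}
v(s)=\frac2s-2\Re\frac1{s+ib}=2\int_0^\infty(1-\cos b\tau)\,e^{-s\tau}d\tau
\end{equation}
is convex.

\head{Approximation away from $y$.}
Let $\delta\in(0,\frac14)$ be a universal constant, to be chosen below. In this section, constants in $O(\cdot)$ may depend on $\delta$, and $\sigma$ is small in terms of $\delta$. Write $\hat x:=\min\{x,1\}$. We claim that for $x>0$, $|x-y|\ge\delta$, and $0\le z\le\sigma x$,
\begin{equation}\label{app}
Z(x,z)=\lambda z\big[q(x)+O(\sigma^2S\hat x)\big]\qquad\text{and}\qquad Y'(x)=\lambda\sigma\big[(xq)'+O(\sigma^2S\hat x)\big].
\end{equation}
Indeed, \eqref{w} gives $w=\lambda v\,\zeta^2/(\zeta^2+c^2)$. So on the set where $|\zeta|\ge\frac\delta2$ and $|\Im\zeta|\le\frac12|\Re\zeta|$ we have $w=O(\lambda S)$ and $w-\lambda v=O(\sigma^2\lambda S)$. By Cauchy's estimates, on a smaller set of this type their $j$-th derivatives ($j\le3$) satisfy the same bounds with an extra factor $|\zeta|^{-j}$. Moreover, $|x-y|\ge\frac\delta3(1+x)$, and \eqref{K} gives
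\[
Z(x,z)=\int_0^z\big[\Re w(x-y+i\tau)-w(-y)\big]d\tau,\qquad Y'(x)=\Im\big[(1+i\sigma)w(x-y+i\sigma x)\big]-\sigma w(-y).
\]
As $w$ is real on $\R$, Taylor expansion at $x-y$ yields \eqref{app} with $w(x-y)-w(-y)$ in place of $\lambda q(x)$. The bounds on $w-\lambda v$ and its derivative then prove \eqref{app}.

With $\beta:=\lambda\sigma S$, we get for the same $x$
\begin{equation}\label{AB}
A=\lambda\varphi'g\,\big[q+O(\sigma^2S\hat x)\big]\qquad\text{and}\qquad B=\lambda\sigma(x^{-3/2}q)'+O(\sigma^2\beta\varphi\hat x).
\end{equation}

\head{The case $y=-1$.}
Here $q(x)=v(1+x)-v(1)\le-\frac{Sx}{1+x}\le-\frac12S\hat x$, so $A\ge0$. Convexity gives $xq'\ge q$, so
\[
(x^{-3/2}q)'=\varphi\left(xq'-\tfrac32q\right)\ge-\tfrac12\varphi q\ge\tfrac14S\varphi\hat x .
\]
Thus also $B\ge0$, and $\cL[Z]\ge0$ follows.

\head{The case $y=1$.}
On $(0,1)$ we have
\[
-q(x)=v(1-x)-v(1)=\sum_{j\ge1}c_jx^j,\qquad c_j=2-2\Re(1+ib)^{-j-1}\ge2-\frac2{1+b^2}=S .
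\]
From \eqref{lap} we also get $c_j\le\min\{4,(j+1)(j+2)b^2\}\le(j+1)(j+2)S$. Let $Q:=-x^{-3/2}q$. Then $Q\ge S$ on $(0,1)$, and
\[
x^{3/2}Q'(x)=\sum_{j\ge1}\left(j-\tfrac32\right)c_jx^{j-1}
\]
is increasing there. If $\delta$ is a small enough universal constant, this sum is at most $-\frac S4$ on $(0,\delta]$ and positive on $[1-\delta,1)$. So there is $x_*\in(\delta,1-\delta)$ with $Q'<0$ on $(0,x_*)$ and $Q'>0$ on $(x_*,1)$.

Since $\varphi Y\to0$ at infinity, we have $\int_{x_*}^\infty B\,dx+\pi=-\varphi(x_*)Y(x_*)$. So \eqref{LZ} gives
\begin{equation}\label{LZ2}
\cL[Z]\ge-\varphi(x_*)Y(x_*)+\int_0^{x_*}\min\{A,B,0\}\,dx+\int_{x_*}^\infty\min\{A-B,0\}\,dx .
\end{equation}
By \eqref{app}, the first term is $\lambda\sigma Q(x_*)+O(\sigma^2\beta)\ge\beta-O(\sigma^2\beta)$. We estimate the integrands in four regions.

On $(0,\delta)$ we have $q\le-Sx$ and $-Q'\ge\frac14S\varphi x$, so \eqref{AB} gives $A,B\ge0$.

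On $(\delta,1-\delta)$ we have $A\ge0$ and $B=-\lambda\sigma Q'+O(\sigma^2\beta)$. By the choice of $x_*$, the integrands in \eqref{LZ2} are $O(\sigma^2\beta)$ there.

On $(1+\delta,\infty)$ we have $q(x)=v(x-1)+S>0$. Also $(xq)'\le S$, because $xv(x-1)$ is decreasing. So \eqref{app} gives
\[
A-B=\lambda\varphi'\,(g-\sigma x)\,q-\lambda\sigma\varphi\,(xq)'+O(\sigma^2\beta\varphi)\ge-\beta\varphi-O(\sigma^2\beta\varphi).
\]
As $\int_1^\infty\varphi\,dx=\frac23$, this region contributes at least $-\frac23\beta-O(\sigma^2\beta)$.

It remains to show that $A\ge B$ when $s=x-1$ satisfies $0<|s|\le\delta$. Let
\[
\ell:=|s|+c\qquad\text{and}\qquad\Gamma:=\frac{c\,(b^2-c^2)}{s^2+(b-c)^2}.
\]
By \eqref{w} we have $0\le\sigma w(1)\le C\Gamma$, and then \eqref{key} gives
\[
-Y'(x)=n(x,1,b)-n(x,1,c)-\sigma w(1)\ge\frac\Gamma{C\ell^2}-C\Gamma .
\]
For $0\le z\le\sigma x$ let $\xi:=|s|+iz$. Then
\[
\theta:=|K(z,b,s)-K(z,c,s)|=\arg(\xi^2+c^2)-\arg(\xi^2+b^2).
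\]
Both arguments lie in $[0,\pi)$, and the first is at most $\frac{3\pi}4$ because $z\le c+\sigma|s|$. This inequality also gives $|\xi^2+b^2|\ge|\xi-ib|^2\ge(s^2+(b-c)^2)/C$. In addition, $|\xi^2+c^2|\ge\frac12|s|\ell$ and $z\le 2c$. Hence
\[
\theta\le C\sin\theta=C\,\frac{2|s|z\,(b^2-c^2)}{|\xi^2+c^2|\,|\xi^2+b^2|}\le\frac{C\Gamma}\ell ,
\]
and so $|Z(x,z)|\le\theta+zw(1)\le C\Gamma/\ell$. It follows that
\[
A-B=\varphi'\big(Z(x,g(x))-Y\big)-\varphi Y'\ge\varphi\,\Gamma\left(\frac1{C\ell^2}-\frac C\ell\right).
\]
The constants here do not depend on $\delta$, so this is positive if $\delta$ is small enough and $\sigma\le\delta$.

With $\delta$ now fixed, \eqref{LZ2} gives $\cL[Z]\ge\frac13\beta-O(\sigma^2\beta)$, which is positive for small $\sigma$.

\section{Proof of Lemma \ref{L2}}\label{S6}

We use the notation $s,a,b,c,H,r,p$ introduced before Lemma \ref{L2}, and write $\mu:=\mu_\sigma$ and $N:=N_\sigma$. For each $y$, apply the fundamental theorem of calculus to $\varphi(x)Z_{y,g(y)}(x,\sigma x)$ on the intervals $(l_j,r_j)$. Accounting for the jump $\pi\varphi(y)$ when $y\in E$, we get $\cL[\Psi_0]=J_1+J_2$, where
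\begin{align*}
J_1&:=\int_E\varphi(x)\left(\pi+\int_0^\infty\big[\sigma v_b(y)-n(x,y,b)\big]dy\right)dx,\\
J_2&:=\int_0^\infty\varphi'(x)\int_0^\infty\big[K(a,b,s)+a\,v_b(y)\big]dy\,dx .
\end{align*}
The exchange of integrals in $J_1$ is justified because its integrand is bounded below by an integrable function, as the next estimates show.

\head{Estimate of $J_1$.}
For $y>2x$, \eqref{n} and \eqref{Kb} give
\[
|\sigma v_b(y)-n(x,y,b)|=\big|\Im\big[(1+i\sigma)(v_b(\zeta)-v_b(-y))\big]\big|\le\frac{C\sigma xb^2}{y^4}\le\frac{C\sigma^3x}{y^2}.
\]
For $y<2x$ we drop $\sigma v_b(y)\ge0$ and write $-n(x,y,b)=[n(x,y,c)-n(x,y,b)]-n(x,y,c)$. By \eqref{key}, the bracket contributes at least $D_\sigma/C$. The remaining term is
\[
n(x,y,\sigma y)=\frac{2\sigma y}{s^2+\sigma^2x^2}-\frac{2\sigma y}{s^2+\sigma^2(x+y)^2}.
\]
With $\alpha:=2\arctan\sigma$, its integral over $y\in(0,2x)$ is
\[
2\pi-2\alpha-\frac{\sin\alpha}2\ln(5-4\cos\alpha)-\left(\pi-\alpha-\arctan\frac{\sin\alpha}{2-\cos\alpha}\right)\cos\alpha=\pi+2\pi\sigma^2+O(\sigma^3).
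\]
Since $\sigma^2\int_E\varphi\,dx\le N$, we obtain
\begin{equation}\label{J1}
J_1\ge C^{-1}D_\sigma-(2\pi+C\sigma)N .
\end{equation}

\head{Reduction of $J_2$ to a neighborhood of the diagonal.}
For $y>2x$ we have
\[
K(a,b,s)+a\,v_b(y)=-\int_0^a\big[\Re v_b(y-x+i\tau)-v_b(y)\big]d\tau\le0 .
\]
Indeed, $v_b(y-x)-v_b(y)\ge\frac xyv_b(y)\ge xb^2y^{-4}$ because $b\le y$, while $\Re v_b(y-x+i\tau)$ differs from $v_b(y-x)$ by at most $C\tau^2b^2y^{-5}\le C\sigma^2xb^2y^{-4}$. As $\varphi'<0$, this region gives a non-negative contribution.

For $y<2x$, \eqref{Kb} shows that
\[
|\varphi'(x)|\big(a\,v_b(y)+|K(a,b,s)|\,\chi_{\{|s|>\eta x\}}\big)\le C\eta^{-3}\sigma\,\varphi(x)\frac{\mu(y)^2}y .
\]
The integral of the right side over $y<2x$ is at most $C\eta^{-3}\sigma N\le C\eta N$. It remains to estimate the integral of $\varphi'(x)K(a,b,s)$ over $W:=\{|s|\le\eta x\}$. We restrict it to $x>\xi$, and will let $\xi\to0$.

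We now compare $K$ with a sum of functions that each depend on only one of $a,b$. Note that $k(\tau,\tau,s)=\frac{4\tau^2}{s(s^2+4\tau^2)}$, and let
\[
L(b,s):=\int_0^bk(\tau,\tau,s)\,\chi_{\{|s|>\eta\tau\}}\,d\tau .
\]
This is odd in $s$, it is non-negative and non-decreasing in $b$ when $s>0$, and
\begin{equation}\label{Lb}
|L(b,s)|\le\min\left\{\frac1\eta,\frac{2b^3}{|s|^3}\right\},\qquad(\pi-\eta)b^2\le\int_\R sL(b,s)\,ds\le\pi b^2 .
\end{equation}
We have
\begin{gather}
K(a,b,s)=\big[K(a,a,s)-L(a,s)\big]+L(b,s)+R,\label{dec}\\
R:=\int_a^b\big[k(a,\tau,s)-k(\tau,\tau,s)\,\chi_{\{|s|>\eta\tau\}}\big]d\tau .\notag
\end{gather}
For fixed $x$, the bracket in \eqref{dec} is bounded and odd in $s$, so it contributes nothing.

\head{The main term.}
By \eqref{Lb}, the part of $W$ where $|s|>\frac12\eta y$ contributes at most $C\eta^{-3}\sigma N\le C\eta N$ in absolute value to the integral of $\varphi'(x)L(b,s)$. The rest equals
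\[
\int_0^\infty\int_0^{\eta y/2}\big[\varphi'(y+s)\chi_{\{y+s>\xi\}}-\varphi'(y-s)\chi_{\{y-s>\xi\}}\big]L(g(y),s)\,ds\,dy .
\]
Where $|y-\xi|\le s$, the points $y$ and $\xi$ are comparable and $g(y)\le C_f\xi^2$. So this set contributes at most
\[
C\xi^{-7/2}\int_0^\infty sL(C_f\xi^2,s)\,ds\le C_f\xi^{1/2}
\]
in absolute value. Where $y-s>\xi$, convexity of $\varphi''$ shows that the bracket is at least $2s\varphi''(y)$. By \eqref{Lb},
\[
\int_0^{\eta y/2}2sL(b,s)\,ds\ge\left(\pi-\eta-\frac{C\sigma}\eta\right)b^2 .
\]
Since $\varphi''(y)g(y)^2=\frac{35}4\varphi(y)\mu(y)^2$, the term $L(b,s)$ in \eqref{dec} contributes at least $(\frac{35\pi}4-C\eta)N$ in the limit $\xi\to0$.

\head{The remainder.}
If $|s|\le r$, then $p\ge\frac1{4H}$, so \eqref{dec}, \eqref{Kb}, and \eqref{Lb} give $|R|\le C\eta^{-1}\le C\eta^{-1}Hp$.

If $|s|>r$, then $p\ge\frac{Hr^2}{2s^2(s^2+H^2)}$. For $\tau',\tau$ between $a$ and $b$ we then have $s^2+(\tau'+\tau)^2\ge(s^2+H^2)/C$, so \eqref{K} gives
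\[
|\partial_ak(\tau',\tau,s)|\le\frac{2r}{|s|^3}+\frac{C|s|H}{(s^2+H^2)^2}.
\]
Together with $|k(\tau,\tau,s)|\le|s|^{-1}$ and $r\le\min\{|s|,H\}$, this yields
\[
|R|\le\frac{2r^3}{|s|^3}+\frac{Cr^2|s|H}{(s^2+H^2)^2}+\frac r{|s|}\chi_{\{|s|\le\eta H\}}\le C(|s|+H)\,p+\frac r{|s|}\chi_{\{|s|\le\eta H\}} .
\]
When $r<|s|\le\eta H$, we also have
\[
\frac r{|s|x}\le\sqrt\eta\,\frac{r^2}{s^2H}+\frac H{\sqrt\eta\,x^2}\le4\sqrt\eta\,p+\frac H{\sqrt\eta\,x^2}.
\]
On $W$ we have $|s|\le\eta x$ and $H\le2\sigma x$, so in all cases
\[
|\varphi'(x)R|\le C\sqrt\eta\,\varphi(x)\,p+\frac{C\varphi(x)}{\sqrt\eta\,x^2}\big(a\chi_{\{|s|\le\eta a\}}+b\chi_{\{|s|\le\eta b\}}\big).
\]
The integral of the right side over $W$ is at most $C\sqrt\eta\,(P_\sigma+N)$.

We conclude that $J_2\ge(\frac{35\pi}4-C\sqrt\eta)N-C\sqrt\eta\,P_\sigma$. Adding \eqref{J1} and using $\frac{35\pi}4-2\pi>20$ proves the lemma.

\end{document}
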